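\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremintro}{Theorem}
\newtheorem{corollaryintro}{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\PBr}{\mathrm{PBr}}
\newcommand{\Db}{\mathrm{D}^b}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
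\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\LL}{\mathbf{L}}

\begin{document}

\title[Non-contractible stability manifolds]{Non-contractible components of the stability manifold for smooth projective threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove the folklore conjecture that the space of Bridgeland stability conditions on a smooth projective variety has contractible connected components. Let $X$ be the iterated blow-up of $\PP^3$ along $n\ge 9$ lines from each ruling of a smooth quadric. We show that $\Stab(X)$ has a component $Y$, containing stability conditions for which all skyscraper sheaves are stable, such that
$$\dim_\Q\,\pi_k(Y)\otimes\Q=\infty\quad\text{for some } k\ge 2.$$
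Thus even the universal cover of $Y$ is not contractible. Components that are not aspherical also occur for rational varieties of every dimension at least three and for finite dimensional algebras. The proof finds $n^2$ commuting autoequivalences, modelled on boundary rotations of a graded surface, in a category whose Grothendieck group has rank $4n+4$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

The \emph{stability conditions} on a triangulated category $\cD$, introduced in \cite{Br07}, form a complex manifold $\Stab(\cD)$ on which the autoequivalences of $\cD$ act. A folklore conjecture predicts that this manifold is contractible whenever it is non-empty, see for instance the introductions of \cite{QW18,PSZ18}. Since one rarely knows all of $\Stab(\cD)$, the conjecture is usually studied one connected component at a time. For the derived category of a smooth projective variety $X$, the components of most interest are those containing \emph{geometric} stability conditions, for which all skyscraper sheaves are stable of the same phase.

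Contractibility has been established for curves \cite{Br07,Ma07,Ok06}, for the geometric components of the projective plane \cite{Li17} and of K3 surfaces of Picard rank one \cite{BB17}, and for several classes of categories of discrete type \cite{QW18,PSZ18}, among other cases.

In this paper, we show that the conjecture fails for smooth projective threefolds. It fails for a component containing geometric stability conditions, and it is not repaired by passing to the universal cover. To our knowledge, no non-contractible component was previously known for a smooth projective variety.

Our examples are as follows. We work over $\CC$. On a smooth quadric in $\PP^3$, choose distinct lines $\ell_1,\dots,\ell_n$ of one ruling and distinct lines $\ell'_1,\dots,\ell'_n$ of the other. Let $X_n$ be obtained from $\PP^3$ by blowing up first the lines $\ell_j$ and then the strict transforms of the lines $\ell'_i$. The category $\Db(X_n)$ has a full exceptional collection of length $4n+4$. In particular, its Grothendieck group is equal to the numerical one, so no choice of lattice is involved in the definition of $\Stab(X_n)$.

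\begin{theoremintro}[Theorem~\ref{thm:main}]\label{intro:main}
For $n\ge 9$, the manifold $\Stab(X_n)$ has a connected component $Y$ such that
\begin{enumerate}
\item $Y$ contains geometric stability conditions;
\item $H_*(Y,\Q)$ is infinite dimensional;
\item $\pi_k(Y)\otimes\Q$ is infinite dimensional for some $k$ with $2\le k\le 8n+8$.
\end{enumerate}
In particular, neither $Y$ nor its universal cover is contractible.
\end{theoremintro}

The same proof applies in higher dimensions and to algebras.

\begin{corollaryintro}[Corollary~\ref{cor:more}]\label{intro:more}
The stability manifold has a connected component that is not aspherical
\begin{enumerate}
\item for some smooth projective rational variety of each dimension $d\ge3$;
\item for the bounded derived category of a finite dimensional algebra whose quiver is acyclic and has $36$ vertices.
\end{enumerate}
\end{corollaryintro}

The idea comes from the computation by Chang, Elagin and Schroll \cite{CES25} of the entropy of the Serre functor on a partially wrapped Fukaya category of a surface. Up to a shift, this functor rotates the boundary components \cite{OPS18}. The main point of \cite[Section 2.1]{CES25} is that every full turn around a boundary component changes the grading near that component by its winding number, independently of what happens at the other components. The entropy depends only on the extreme rates of change. The upper one is related to stability conditions through the global dimension function, see \cite{WZ26}.

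We keep track of all the rates at once. Given $N$ commuting rotations with non-zero winding numbers, the phases of the $N$ boundary objects define a $\Z^N$-equivariant map $\Stab(\cD)\to\R^N$. A contractible manifold of dimension less than $N$ admits no such map. For a single surface this gives nothing, because the rank of the Grothendieck group grows with the number of boundary components. On $X_n$, however, each of the $n^2$ pairs of intersecting lines contributes the Fukaya category of a pair of pants (Example~\ref{ex:pants}). One boundary component of each pair of pants has winding number $-2$, and its rotation extends to $\Db(X_n)$. So the number of rotations is quadratic in $n$, while the dimension of $\Stab(X_n)$ is linear.

It remains to show that the rotations preserve one component and still commute on its universal cover. We express them by mutations and use the following general result. Here a \emph{marking} of an exceptional collection is a coherent lift, to the universal cover, of the stability conditions attached to the collection (Definition~\ref{def:marking}).

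\begin{theoremintro}[Theorem~\ref{thm:braid}]\label{intro:braid}
The action of the braid group on full exceptional collections lifts to an action on marked full exceptional collections. Mutation of a completely orthogonal pair does not change the marking.
\end{theoremintro}

Stability conditions attached to exceptional collections, and their behaviour under mutation, were first studied by Macr\`i \cite{Ma07}; see \cite{CP10} for gluing along more general decompositions. Our proof of Theorem~\ref{intro:braid} uses the glued t-structures of \cite{BBD82,Be06}, which make the braid relations easy to see.

\medskip
Finally, we discuss connectedness. Fukaya categories of surfaces, whose stability conditions are related to flat structures in \cite{HKK17}, have already provided counterexamples to the transitivity of the braid group action on full exceptional collections \cite{CHS23} and to the existence of stability conditions \cite{HW25}. Blowing up intersecting rational curves in order to realize such categories inside a threefold is an idea of Kuznetsov \cite{K13}; see also \cite{AK25}. Combining his construction with a symmetry argument in the spirit of \cite{CHS23} gives the following complement to Theorem~\ref{intro:main}.

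\begin{theoremintro}[Theorem~\ref{thm:disconnected}]\label{intro:disconnected}
Let $X'$ be the blow-up of $\PP^3$ along a line and then along the strict transform of a smooth conic meeting the line in two points. Then $\Stab(X')$ has infinitely many connected components.
\end{theoremintro}

We also show that the full stability manifold of a general quintic threefold is not contractible (Proposition~\ref{prop:quintic}). Our method does not determine the degree $k$ in Theorem~\ref{intro:main}, and it does not affect Bridgeland's conjecture on K3 surfaces \cite{Br08}.

\section{Preliminaries}

Throughout, $\cD$ is an admissible subcategory of the bounded derived category $\Db(X)$ of a smooth complex projective variety. We write $\Hom^\bullet(E,F)=\bigoplus_p\Hom(E,F[p])[-p]$. Pull-backs are derived.

\subsection{Stability conditions}

Let $\Lambda$ be the numerical Grothendieck group of $\cD$ and let $r$ be its rank. We denote by $\Stab(\cD)$ the space of stability conditions $\sigma=(Z,\cP)$ satisfying the support property with respect to $\Lambda$, and we set $\Stab(X)=\Stab(\Db(X))$. For $E\neq0$, the largest phase of a Harder--Narasimhan factor of $E$ is denoted by $\phi^+_\sigma(E)$.

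\begin{theorem}[{\cite{Br07}, \cite[Appendix A]{BMS16}}]\label{thm:bridgeland}
The space $\Stab(\cD)$ is metrizable, and $\sigma\mapsto Z$ is a local homeomorphism to $\Hom(\Lambda,\CC)\cong\R^{2r}$. For every $E\ne0$, the function $\sigma\mapsto\phi_\sigma^+(E)$ is continuous.
\end{theorem}

An autoequivalence $\Phi$ acts on $\Stab(\cD)$ by the homeomorphism $(Z,\cP)\mapsto(Z\circ\Phi^{-1},\Phi\cP)$. For $\theta\in\R$, let $\mathbb H_\theta=\{\rho\, e^{\sqrt{-1}\pi t}\mid\rho>0,\ \theta<t<\theta+1\}$.

\begin{lemma}[{\cite[Proposition 5.3]{Br07}, \cite[Section 5]{Br09}}]\label{lem:chart}
Let $\cH$ be the heart of a bounded t-structure. Assume that $\cH$ has finite length and that the classes of its simple objects form a basis of $\Lambda$. If $Z\in\Hom(\Lambda,\CC)$ sends all simple objects to $\mathbb H_\theta$, then there is a unique $(Z,\cP)\in\Stab(\cD)$ with $\cP(\theta,\theta+1]=\cH$. It depends continuously on $Z$.
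\end{lemma}

\subsection{Exceptional collections and braid groups}

Let $\EE=(E_1,\dots,E_r)$ be a full exceptional collection in $\cD$, so that $\Hom^\bullet(E_j,E_i)=0$ for $j>i$. The classes $[E_i]$ form a basis of $K_0(\cD)=\Lambda$.

\begin{proposition}[{\cite[Section 1.4]{BBD82}, \cite[Section 2.1]{Be06}}]\label{prop:glue}
The extension closure $\cU$ of the objects $E_i[k]$, $k\ge0$, is the aisle $\cD^{\le0}$ of a bounded t-structure. Its heart has finite length and has exactly $r$ simple objects $G_1,\dots,G_r$. They satisfy $G_i\in\langle E_1,\dots,E_i\rangle$ and
\begin{equation}\label{eq:simples}
[G_i]\in[E_i]+\sum_{j<i}\Z[E_j].
\end{equation}
\end{proposition}

This is the t-structure glued from the standard ones along the filtration by the subcategories $\langle E_1,\dots,E_i\rangle$, and the $G_i$ are the intermediate extensions. No condition is imposed on the degrees of the morphisms between the $E_i$.

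The \emph{left mutation} $\LL_EF$ is defined by the triangle
\begin{equation}\label{eq:mutation}
\Hom^\bullet(E,F)\otimes E\to F\to\LL_EF.
\end{equation}
The braid group $\Br_r$, with standard generators $b_1,\dots,b_{r-1}$, acts on the left on full exceptional collections \cite{Bo89}: the generator $b_i$ replaces $(E_i,E_{i+1})$ by $(\LL_{E_i}E_{i+1},E_i)$. This action commutes with autoequivalences. From now on, we identify collections whose members agree up to isomorphism and shifts. With this convention, the exceptional pairs in $\Db(\PP^1)$ are the pairs $(\cO(k),\cO(k+1))$. All of them are full, and they form a single $\Br_2$-orbit.

We need some standard facts on the pure braid group $\PBr_m\subset\Br_m$, see \cite[Section 1.3]{KT08}. It is generated by
$$a_{st}=(b_{t-1}\cdots b_{s+1})\,b_s^2\,(b_{t-1}\cdots b_{s+1})^{-1},\qquad 1\le s<t\le m,$$
and its abelianization is free abelian on these elements. For $s<t<u<v$ one has
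\begin{gather}
a_{st}a_{su}a_{tu}=a_{su}a_{tu}a_{st}=a_{tu}a_{st}a_{su},\label{eq:P1}\\
[a_{st},a_{uv}]=[a_{sv},a_{tu}]=1,\label{eq:P2}\\
a_{su}^{-1}a_{tv}a_{su}=[a_{sv},a_{uv}]\,a_{tv}\,[a_{sv},a_{uv}]^{-1},\label{eq:P3}
\end{gather}
where $[x,y]=xyx^{-1}y^{-1}$, and \eqref{eq:P1} holds for all $s<t<u$. For $m=2n$, we call $a_{st}$ \emph{mixed} if $s\le n<t$.

\begin{lemma}\label{lem:abelian}
The quotient of $\PBr_{2n}$ by the normal closure of the non-mixed generators is abelian.
\end{lemma}

\begin{proof}
At least one of the three generators in \eqref{eq:P1} is not mixed, so the other two commute in the quotient. Hence any two generators with a common index commute there. By \eqref{eq:P2} and \eqref{eq:P3}, so do any two generators without a common index.
\end{proof}

Doubling every strand gives the \emph{cabling} homomorphism
$$c\colon\Br_m\to\Br_{2m},\qquad c(b_s)=b_{2s}b_{2s-1}b_{2s+1}b_{2s}.$$
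Conjugation by $c(\alpha)$ permutes the commuting elements $b_1,b_3,\dots,b_{2m-1}$ in the way $\alpha$ permutes the strands. Thus the abelian group $K_m$ that they generate is normalized by $c(\Br_m)$ and centralized by $c(\PBr_m)$. If a collection is divided into consecutive pairs, then $c(b_s)$ mutates the $(s+1)$-st pair to the left through the $s$-th pair.

\subsection{Spherical twists and blow-ups}\label{sec:twists}

Let $X$ be a smooth projective threefold. A \emph{$(-1,-1)$-curve} is a smooth rational curve $C\subset X$ with normal bundle $\cO_C(-1)^{\oplus2}$. By \cite{ST01}, the sheaf $S=\cO_C(-1)$ is spherical, and there is a Fourier--Mukai autoequivalence $T_S$ with triangles
\begin{equation}\label{eq:twist}
\Hom^\bullet(S,E)\otimes S\to E\to T_SE.
\end{equation}
One has $T_SS\cong S[-2]$, and the twists of disjoint curves commute. Since $\omega_X$ is trivial on $C$, the spaces $\Hom^\bullet(S,E)$ and $\Hom^\bullet(E,S)$ have the same dimension. They vanish if $E$ is a line bundle of degree $0$ on $C$, or if the support of $E$ is disjoint from $C$. In these cases $T_SE\cong E$.

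\begin{theorem}[\cite{Or92}]\label{thm:orlov}
Let $\pi\colon\widetilde X\to X$ be the blow-up along a smooth, possibly disconnected, curve $\Gamma$, with exceptional divisor $\iota\colon D\to\widetilde X$ and projection $q\colon D\to\Gamma$. The functors $\iota_*(q^*(-)\otimes\cO_D(D))$ and $\pi^*$ are fully faithful, and they give a semiorthogonal decomposition $\Db(\widetilde X)=\langle\Db(\Gamma),\Db(X)\rangle$.
\end{theorem}

\section{Main results}

We first prove a criterion for a component of $\Stab(\cD)$ not to be aspherical. We then check it for the threefolds $X_n$.

\subsection{Key technical results}

The next definition extracts the properties of full turns around boundary components that we need.

\begin{definition}\label{def:rotations}
A \emph{system of $N$ rotations} in $\cD$ consists of pairwise commuting autoequivalences $R_1,\dots,R_N$, non-zero objects $S_1,\dots,S_N$, and non-zero integers $\omega_1,\dots,\omega_N$, called \emph{winding numbers}, such that
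$$R_eS_e\cong S_e[-\omega_e]\qquad\text{and}\qquad R_eS_f\cong S_f\quad\text{for }f\ne e.$$
\end{definition}

For example, the inverse twists of $N$ disjoint $(-1,-1)$-curves form a system of rotations with all winding numbers equal to $-2$. A system of rotations defines an action of $\Z^N$ on $\Stab(\cD)$, where $t$ acts by $R^t=R_1^{t_1}\cdots R_N^{t_N}$.

\begin{lemma}\label{lem:key}
Suppose that $\cD$ has a system of $N$ rotations.
\begin{enumerate}
\item The action of $\Z^N$ on $\Stab(\cD)$ is free.
\item Let $M$ be a non-empty manifold of real dimension less than $N$, with an action of $\Z^N$ and an equivariant continuous map $M\to\Stab(\cD)$. Then $H_*(M,\Q)$ is infinite dimensional.
\end{enumerate}
\end{lemma}

\begin{proof}
We have
$$\phi^+_{R^t\sigma}(S_e)=\phi^+_\sigma(R^{-t}S_e)=\phi^+_\sigma(S_e)+t_e\omega_e.$$
So the continuous map $\sigma\mapsto(\phi^+_\sigma(S_e)/\omega_e)_e$ from $\Stab(\cD)$ to $\R^N$ is equivariant for the action of $\Z^N$ on $\R^N$ by translations. This proves (1). It also shows that the action on $M$ is free and properly discontinuous. Hence $M/\Z^N$ is a manifold of dimension less than $N$.

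Assume that $H_*(M,\CC)$ is finite dimensional, and let $q$ be maximal with $H_q(M,\CC)\ne0$. The group $\Z^N$ has a common eigenvector in this space. Let $\chi$ be the inverse of its character, and consider the Cartan--Leray spectral sequence
$$E^2_{a,b}=H_a\bigl(\Z^N,H_b(M,\CC)\otimes\chi\bigr)\ \Longrightarrow\ H_{a+b}(M/\Z^N,\chi).$$
The terms with $a>N$ or $b>q$ vanish, so $E^2_{N,q}=E^\infty_{N,q}$. This term is isomorphic to $(H_q(M,\CC)\otimes\chi)^{\Z^N}\ne0$. Thus $M/\Z^N$ has non-zero homology with local coefficients in degree $N+q$, which exceeds its dimension. This is a contradiction.
\end{proof}

We want to apply Lemma~\ref{lem:key} to the universal cover of a component. For this we attach a family of convex subsets of $\Stab(\cD)$ to each full exceptional collection $\EE=(E_1,\dots,E_r)$.

A \emph{phase function} is a real function $\phi$ on the set of objects $E_i[k]$, $k\in\Z$, with $\phi(E[1])=\phi(E)+1$. Phase functions form an affine space $\mathbb A(\EE)\cong\R^r$. A real number $\theta$ is \emph{regular} for $\phi$ if it is not a value of $\phi$. For regular $\theta$, let
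$$\cU(\EE,\phi,\theta)=\text{the extension closure of }\{E_i[k]\mid\phi(E_i[k])>\theta\}.$$
Proposition~\ref{prop:glue}, applied to suitable shifts of the $E_i$, shows that this is the aisle of a bounded t-structure with a heart $\cH(\EE,\phi,\theta)$ of finite length. Let
$$V(\EE,\phi,\theta)\subset\Stab(\cD)$$
be the set of stability conditions given by Lemma~\ref{lem:chart} for this heart and this $\theta$. We call it a \emph{chart} of $\EE$. The central charge identifies it with a convex open subset of $\Hom(\Lambda,\CC)$. For fixed $\theta$, the chart is locally constant as a function of $\phi$. Note that its definition does not refer to the order of the collection.

\begin{lemma}\label{lem:intersection}
If $\theta_1,\dots,\theta_m$ are regular for $\phi$, then $\bigcap_lV(\EE,\phi,\theta_l)$ is non-empty and connected.
\end{lemma}

\begin{proof}
Write $\cU_\theta$, $\cH_\theta$ and $V_\theta$ for short. Let $\mathcal C$ be the convex set of those $Z$ which, for every $l$, send the simple objects of $\cH_{\theta_l}$ to $\mathbb H_{\theta_l}$. Put $Z(E_i)=\rho^i e^{\sqrt{-1}\pi\phi(E_i)}$. By \eqref{eq:simples}, the $i$-th simple object of $\cH_\theta$ has central charge $\rho^ie^{\sqrt{-1}\pi t}+O(\rho^{i-1})$, where $t$ is the element of $\phi(E_i)+\Z$ lying in $(\theta,\theta+1)$. Hence $Z\in\mathcal C$ for $\rho\gg0$, and $\mathcal C$ is non-empty.

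It now suffices to show that for $Z\in\mathcal C$ and $\theta,\theta'\in\{\theta_1,\dots,\theta_m\}$, the points of $V_\theta$ and $V_{\theta'}$ with central charge $Z$ coincide. Indeed, the intersection is then homeomorphic to $\mathcal C$. Since $V_{\theta+1}=V_\theta$, we may assume that $\theta<\theta'<\theta+1$. Then $\cU_\theta[1]\subset\cU_{\theta'}\subset\cU_\theta$. Therefore $\cH_{\theta'}$ is a tilt of $\cH_\theta$ in the sense of \cite{HRS96}: the categories
$$\cT=\cH_\theta\cap\cH_{\theta'},\qquad\cF=\cH_\theta\cap\cH_{\theta'}[-1]$$
form a torsion pair in $\cH_\theta$, and $\cH_{\theta'}$ is the extension closure of $\cF[1]$ and $\cT$.

Let $(Z,\cP)\in V_\theta$. Non-zero objects of $\cT$ have central charge in $\mathbb H_\theta\cap\mathbb H_{\theta'}$. The last Harder--Narasimhan factor of such an object is a quotient of it in $\cH_\theta$, so it lies in $\cT$ as well. Hence $\cT\subset\cP(\theta',\theta+1]$. In the same way, using subobjects, $\cF\subset\cP(\theta,\theta')$. It follows that $\cH_{\theta'}\subset\cP(\theta',\theta'+1]$. Both sides are hearts of bounded t-structures, so they are equal, and $(Z,\cP)\in V_{\theta'}$.
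\end{proof}

For $\phi\in\mathbb A(\EE)$, define $b_i\phi\in\mathbb A(b_i\EE)$ by assigning the phase $\phi(E_{i+1})$ to $\LL_{E_i}E_{i+1}$ and keeping the phases of the other members. Set
$$\mathbb A_i(\EE)=\{\phi\mid\phi(E_i)-\phi(E_{i+1})>p\ \text{ whenever }\Hom(E_i,E_{i+1}[p])\ne0\}.$$
This is an open half-space, unless $\Hom^\bullet(E_i,E_{i+1})=0$, in which case it is all of $\mathbb A(\EE)$.

\begin{lemma}\label{lem:samechart}
If $\phi\in\mathbb A_i(\EE)$ and $\theta$ is regular for $\phi$, then
$$V(\EE,\phi,\theta)=V(b_i\EE,b_i\phi,\theta).$$
\end{lemma}

\begin{proof}
Put $W=\Hom^\bullet(E_i,E_{i+1})\otimes E_i$, and suppose that $\phi(E_{i+1}[k])>\theta$. By the assumption on $\phi$, the objects $W[k]$ and $W[k+1]$ are sums of shifts of $E_i$ of phase greater than $\theta$. So they belong to both aisles. By \eqref{eq:mutation}, each of the two aisles then contains both $E_{i+1}[k]$ and $\LL_{E_i}E_{i+1}[k]$. The remaining generators of the aisles are the same. Hence the aisles are equal, and so are the charts.
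\end{proof}

By Lemma~\ref{lem:intersection}, the component of $\Stab(\cD)$ containing $V(\EE,\phi,\theta)$ does not depend on $\theta$. It is locally constant in $\phi$, so it depends only on $\EE$. We denote it by $Y(\EE)$. Lemma~\ref{lem:samechart} gives
\begin{equation}\label{eq:component}
Y(\beta\EE)=Y(\EE)\qquad\text{for all }\beta\in\Br_r.
\end{equation}
Fix such a component $Y$, with universal covering $p\colon\widetilde Y\to Y$.

\begin{definition}\label{def:marking}
Let $Y(\EE)=Y$. A \emph{marking} $s$ of $\EE$ is a family of continuous sections $s_{\phi,\theta}\colon V(\EE,\phi,\theta)\to\widetilde Y$ of $p$, one for each $\phi\in\mathbb A(\EE)$ and each $\theta$ regular for $\phi$, such that
\begin{enumerate}
\item $s_{\phi,\theta}$ and $s_{\phi,\theta'}$ agree on the intersection of their domains;
\item for fixed $\theta$, the section $s_{\phi,\theta}$ is locally constant as a function of $\phi$.
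\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:marking}
The markings of $\EE$ are the global sections of a constant sheaf of sets $\mathcal L_\EE$ on $\mathbb A(\EE)$. For any $\phi$ and any regular $\theta$, the map $s\mapsto s_{\phi,\theta}$ is a bijection from markings to continuous sections of $p$ over $V(\EE,\phi,\theta)$. In particular, the deck transformations of $p$ act simply transitively on the markings of $\EE$.
\end{lemma}

\begin{proof}
The open sets $O_\theta=\{\phi\mid\theta\text{ is regular for }\phi\}$ cover $\mathbb A(\EE)$. On $O_\theta$ we have a locally constant sheaf whose stalk at $\phi$ is the set of continuous sections of $p$ over $V(\EE,\phi,\theta)$. Charts are convex, so such a section exists and is unique once its value at one point is prescribed.

Let $\phi\in O_\theta\cap O_{\theta'}$. By Lemma~\ref{lem:intersection} for two charts, each section over $V(\EE,\phi,\theta)$ agrees on the overlap with exactly one section over $V(\EE,\phi,\theta')$. These bijections are locally constant in $\phi$. They satisfy the cocycle condition, since triple intersections are non-empty. So the sheaves glue to a locally constant sheaf $\mathcal L_\EE$ whose global sections are the markings. It is constant because $\mathbb A(\EE)$ is an affine space.
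\end{proof}

By Lemma~\ref{lem:samechart}, the map $\phi\mapsto b_i\phi$ identifies $\mathcal L_\EE$ with $\mathcal L_{b_i\EE}$ over the non-empty connected open set $\mathbb A_i(\EE)$. Hence there is a unique bijection $s\mapsto b_is$ from markings of $\EE$ to markings of $b_i\EE$ such that
\begin{equation}\label{eq:transport}
(b_is)_{b_i\phi,\theta}=s_{\phi,\theta}\qquad\text{for all }\phi\in\mathbb A_i(\EE)\text{ and all regular }\theta.
\end{equation}

\begin{theorem}[Theorem~\ref{intro:braid}]\label{thm:braid}
The bijections $(\EE,s)\mapsto(b_i\EE,b_is)$ define an action of $\Br_r$ on the set of marked full exceptional collections with $Y(\EE)=Y$. If $\Hom^\bullet(E_i,E_{i+1})=0$, then $b_i$ and $b_i^{-1}$ interchange $E_i$ and $E_{i+1}$ and leave the marking unchanged.
\end{theorem}

\begin{proof}
Choose $\phi$ such that $\phi(E_i)-\phi(E_{i+1})$ and $\phi(E_{i+1})-\phi(E_{i+2})$ are large, and choose a regular $\theta$. Both $b_ib_{i+1}b_i$ and $b_{i+1}b_ib_{i+1}$ replace $(E_i,E_{i+1},E_{i+2})$ by
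$$(\LL_{E_i}\LL_{E_{i+1}}E_{i+2},\ \LL_{E_i}E_{i+1},\ E_i),$$
with phases $\phi(E_{i+2})$, $\phi(E_{i+1})$, $\phi(E_i)$. Call the resulting phase function $\phi'$. In each of the six mutations involved, the left object of the pair has much larger phase than the right one. So \eqref{eq:transport} applies at every step, and both resulting markings have the value $s_{\phi,\theta}$ at $(\phi',\theta)$. They are equal by Lemma~\ref{lem:marking}. The relation $b_ib_j=b_jb_i$ for $|i-j|\ge2$ is checked in the same way at a point of $\mathbb A_i(\EE)\cap\mathbb A_j(\EE)$.

If $\Hom^\bullet(E_i,E_{i+1})=0$, then $\EE$ and $b_i\EE$ have the same members, $b_i\phi=\phi$, and \eqref{eq:transport} holds for all $\phi$. So $b_is=s$. The same applies to $b_i\EE$, which gives the claim for $b_i^{-1}$.
\end{proof}

We call a mutation as in the last assertion an \emph{orthogonal transposition}. We can now state the criterion.

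\begin{proposition}\label{prop:criterion}
Let $\EE$ be a full exceptional collection of length $r$ in $\cD$, and let $(R_{ij})_{1\le i,j\le n}$ be a system of $n^2>2r$ rotations. Suppose that there is a homomorphism $\beta\colon\PBr_{2n}\to\Br_r$ such that
\begin{enumerate}
\item[(a)] $\beta(a_{i,n+j})\EE=R_{ij}\EE$ for all $i,j$;
\item[(b)] for every non-mixed $a_{st}$, the braid $\beta(a_{st})$ is given by a word that takes $\EE$ to itself through orthogonal transpositions.
\end{enumerate}
Then, for $Y=Y(\EE)$, the space $H_*(Y,\Q)$ is infinite dimensional, and so is $\pi_k(Y)\otimes\Q$ for some $2\le k\le2r$.
\end{proposition}

\begin{proof}
Put $N=n^2$. For $e=(i,j)$, write $R_e=R_{ij}$ and $a_e=a_{i,n+j}$. By (a) and \eqref{eq:component}, we have $R_eY=Y(R_e\EE)=Y$. So $\Z^N$ acts on $Y$, and the first claim follows from Lemma~\ref{lem:key}.

Let $\Gamma$ be the group of pairs $(t,h)$, where $t\in\Z^N$ and $h$ is a homeomorphism of $\widetilde Y$ covering $R^t$. It acts on marked collections: $(t,h)$ sends $(\EE',s)$ to $R^t\EE'$, with the marking whose value at $(\phi\circ R^{-t},\theta)$ is $h\circ s_{\phi,\theta}\circ R^{-t}$. By \eqref{eq:transport}, this action commutes with that of $\Br_r$. We let $\PBr_{2n}$ act through $\beta$.

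Fix a marking $s$ of $\EE$ and put $x=(\EE,s)$. By (a) and Lemma~\ref{lem:marking}, there is $\widetilde R_e\in\Gamma$, lying over the $e$-th basis vector of $\Z^N$, with
$$\widetilde R_ex=a_ex.$$
By (b) and Theorem~\ref{thm:braid}, the non-mixed generators fix $x$. As the two actions commute, the set of $\alpha\in\PBr_{2n}$ with $\alpha x\in\Gamma x$ is a subgroup. It contains all generators, so $\PBr_{2n}x\subset\Gamma x$. A braid fixing $x$ fixes every point of $\Gamma x$. Hence the stabilizer of $x$ is normal in $\PBr_{2n}$, and by Lemma~\ref{lem:abelian} it contains all commutators. Therefore
$$\widetilde R_e\widetilde R_fx=a_fa_ex=a_ea_fx=\widetilde R_f\widetilde R_ex.$$
So the homeomorphisms underlying $\widet{R}_e\widetilde R_f$ and $\widetilde R_f\widetilde R_e$ cover the same map of $Y$ and agree on the image of $s_{\phi,\theta}$. Since $\widetilde Y$ is connected, they are equal.

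Thus the $\widetilde R_e$ define an action of $\Z^N$ on $\widetilde Y$ for which $p$ is equivariant. By Lemma~\ref{lem:key}, $H_*(\widetilde Y,\Q)$ is infinite dimensional. It is concentrated in degrees at most $2r$. By \cite{Se53}, if a simply connected space has finite dimensional rational homotopy groups in degrees at most $2r$, then the same is true of its rational homology. Since $\pi_k(\widetilde Y)=\pi_k(Y)$ for $k\ge2$, the second claim follows.
\end{proof}

\subsection{Rotations on the threefolds $X_n$}\label{sec:threefold}

Write $X=X_n$, and let $\pi$ be the composition of the two blow-ups
$$X\xrightarrow{\ \pi_2\ }X^\circ\xrightarrow{\ \pi_1\ }\PP^3.$$
We set $E(k)=E\otimes\pi^*\cO(k)$. Let $D_j^\circ\subset X^\circ$ be the exceptional divisor over $\ell_j$, let $D_j=\pi_2^{-1}(D^\circ_j)$, and let $F_i\subset X$ be the exceptional divisor over the strict transform of $\ell'_i$. Put
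$$A_i=\cO_{F_i}(F_i),\qquad B_j=\cO_{D_j}(D_j)=\pi_2^*\cO_{D_j^\circ}(D_j^\circ).$$
By Theorem~\ref{thm:orlov}, the categories $\cA_i=\langle A_i(-1),A_i\rangle$ and $\cB_j=\langle B_j(-1),B_j\rangle$ are equivalent to $\Db(\PP^1)$, and
\begin{equation}\label{eq:sod}
\Db(X)=\langle\cA_1,\dots,\cA_n,\cB_1,\dots,\cB_n,\cO(-3),\cO(-2),\cO(-1),\cO\rangle.
\end{equation}
Let $\EE$ be the resulting full exceptional collection of $r=4n+4$ sheaves. The categories $\cA_i$ are pairwise orthogonal, because their supports are disjoint. The same holds for the $\cB_j$.

Let $x_{ij}=\ell'_i\cap\ell_j$. The strict transform of $\ell'_i$ meets $D^\circ_j$ transversally in a single point, which lies over $x_{ij}$. So $D_j$ is the blow-up of the ruled surface $D_j^\circ$ in $n$ points on distinct fibres. The fibre of $D_j\to\ell_j$ over $x_{ij}$ is the reduced union of two $(-1)$-curves. One of them is $e_{ij}=D_j\cap F_i$, a fibre of $F_i\to\ell'_i$. The other, $C_{ij}$, is the strict transform of a fibre of $D^\circ_j$. We have
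\begin{equation}\label{eq:numbers}
D_j\cdot C_{ij}=-1,\quad F_i\cdot C_{ij}=1,\quad D_j\cdot e_{ij}=0,\quad F_i\cdot e_{ij}=-1.
\end{equation}
The normal bundle of $C_{ij}$ in $X$ is therefore an extension of $\cO(-1)$ by $\cO(-1)$, so $C_{ij}$ is a $(-1,-1)$-curve. These curves are disjoint, as they lie over distinct points of $\PP^3$. Hence
$$S_{ij}=\cO_{C_{ij}}(-1),\qquad R_{ij}=T_{S_{ij}}^{-1}$$
is a system of $n^2$ rotations. By Section~\ref{sec:twists}, $R_{ij}$ fixes all members of $\EE$ outside $\cA_i$ and $\cB_j$. The next lemma describes what it does to these two subcategories.

\begin{lemma}\label{lem:pants}
The category $\cW=\langle\cA_i,\cB_j\rangle$ contains $S_{ij}$ and has semiorthogonal decompositions
$$\cW=\langle R_{ij}\cB_j,\cA_i\rangle=\langle R_{ij}\cA_i,R_{ij}\cB_j\rangle.$$
\end{lemma}

\begin{proof}
We drop the indices and write $T=R^{-1}$. A linear form that vanishes at $x$, but not on $\ell$, gives an injection $B(-1)\to B$ with cokernel $\cO_{C\cup e}(D)\in\cB$. Similarly, $\cO_e(-1)\in\cA$. By \eqref{eq:numbers}, there is an exact sequence
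\begin{equation}\label{eq:S}
0\to\cO_e(-1)\to\cO_{C\cup e}(D)\to S\to0.
\end{equation}
So $S\in\cW$, and $T$ restricts to an autoequivalence of $\cW$. This gives $\cW=\langle R\cA,R\cB\rangle$.

We claim that $\Hom^\bullet(T\cA,\cB)=0$. The derived dual of $A$ is $\cO_F[-1]$, and the divisors $F$ and $D$ meet transversally along $e$. Hence
\begin{equation}\label{eq:AB}
\Hom^\bullet(A(k),B(l))\cong H^\bullet(e,\cO_e)[-1]=\CC[-1]\qquad\text{for all }k,l.
\end{equation}
The resolution $\cO\to\cO(F)$ of $A$ gives $\Hom^\bullet(A(k),S)\cong H^\bullet(C,\cO_C(-2))$. Thus $\Hom^\bullet(S,A(k))$ is one-dimensional. Since $\cO_F(D)=\cO_F(e)\cong\cO_F(1)$, there is an exact sequence
$$0\to B\to\cO(D+F)/\cO\to A(1)\to0.$$
Both $\cO$ and $\cO(D+F)$ have degree $0$ on $C$, so $\Hom^\bullet(S,-)$ vanishes on all twists of the middle term. Consequently the connecting morphism $A(k)\to B(k-1)[1]$ induces an isomorphism on $\Hom^\bullet(S,-)$. The composition map
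$$\Hom^\bullet(A(k),B(k-1))\to\Hom^\bullet(S,A(k))^*\otimes\Hom^\bullet(S,B(k-1))$$
is therefore a non-zero map of one-dimensional spaces. Applying $\Hom^\bullet(-,B(k-1))$ to \eqref{eq:twist}, we obtain
$$\Hom^\bullet(T(A(k)),B(k-1))=0.$$
A linear form that does not vanish at $x$ gives a morphism $B(k-1)\to B(k)$ whose cone is supported away from $F\cup C$. Since $T(A(k))$ is supported on $F\cup C$, we also have $\Hom^\bullet(T(A(k)),B(k))=0$. The objects $B(k-1)$ and $B(k)$ generate $\cB$, and $k$ is arbitrary, so the claim follows.

Thus $T\cA$ is contained in the left orthogonal of $\cB$ in $\cW$. This orthogonal is equivalent to $\cW/\cB\simeq\Db(\PP^1)$, where every exceptional pair is full. Hence $\cW=\langle\cB,T\cA\rangle$. Applying $R$ gives $\cW=\langle R\cB,\cA\rangle$.
\end{proof}

\begin{lemma}\label{lem:beta}
There is a homomorphism $\beta\colon\PBr_{2n}\to\Br_{4n}\subset\Br_r$ satisfying conditions {\rm(a)} and {\rm(b)} of Proposition~\ref{prop:criterion} for $\EE$ and the $R_{ij}$.
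\end{lemma}

\begin{proof}
Consider the cabling map $c\colon\Br_{2n}\to\Br_{4n}$ and the group $K=K_{2n}$. A word in the generators $b_s^{\pm1}$ with $s\ne n$ acts on $\EE$, through $c$, by orthogonal transpositions. It only permutes the pairs generating the $\cA_i$ among themselves, and likewise for the $\cB_j$. In particular, $c(a_{st})$ satisfies (b) when $a_{st}$ is not mixed.

The braid relations give
$$a_{i,n+j}=u^{-1}b_n^2u,\qquad u=(b_{n-1}\cdots b_i)(b_{n+1}^{-1}\cdots b_{n+j-1}^{-1}).$$
The collection $c(u)\EE$ is a reordering of $\EE$ in which the $n$-th pair generates $\cA_i$ and the $(n+1)$-st pair generates $\cB_j$. By Lemma~\ref{lem:pants}, two applications of $c(b_n)$ change these subcategories as follows:
$$(\cA_i,\cB_j)\longmapsto(R_{ij}\cB_j,\cA_i)\longmapsto(R_{ij}\cA_i,R_{ij}\cB_j).$$
The other members are fixed by both $c(b_n^2)$ and $R_{ij}$. So $c(b_n^2u)\EE$ and $R_{ij}c(u)\EE$ differ at most in the choice of exceptional pairs in $R_{ij}\cA_i$ and $R_{ij}\cB_j$. These categories are equivalent to $\Db(\PP^1)$, so the two collections differ by an element of $K$. Since $c(u)$ normalizes $K$ and mutations commute with $R_{ij}$, we get
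$$c(a_{i,n+j})\EE=\kappa_{ij}R_{ij}\EE\qquad\text{for some }\kappa_{ij}\in K.$$

The abelianization of $\PBr_{2n}$ is free on the $a_{st}$. So there is a homomorphism $\kappa\colon\PBr_{2n}\to K$ sending $a_{i,n+j}$ to $\kappa_{ij}$ and the non-mixed generators to $1$. Set $\beta(\alpha)=\kappa(\alpha)^{-1}c(\alpha)$. This is a homomorphism, because $K$ is abelian and is centralized by $c(\PBr_{2n})$. It satisfies (a) and (b) by construction.
\end{proof}

\begin{lemma}\label{lem:geometric}
The component $Y(\EE)$ contains a geometric stability condition.
\end{lemma}

\begin{proof}
Let $\cU$ be the aisle generated by the sheaves of $\EE$. Let $\cH$ be its heart, with simple objects $G_1,\dots,G_r$ as in Proposition~\ref{prop:glue}. Thus $\cH=\cH(\EE,\phi,0)$, where $\phi$ takes the value $\frac12$ on these sheaves.

Let $z\in X$ be a point, with images $z^\circ\in X^\circ$ and $y\in\PP^3$. We first show that the ideal sheaf $I_z$ lies in $\cU$. It is the fibre of the composition
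$$\cO_X\to\pi^*\cO_y\to\pi_2^*\cO_{z^\circ}\to\cO_z,$$
so it suffices to check that the fibres of the three maps lie in $\cU$.

The first fibre is $\pi^*I_y$, which lies in $\cU$ by the Koszul resolution $\cO(-3)\to\cO(-2)^{\oplus3}\to\cO(-1)^{\oplus3}$ of $I_y$. The third fibre is zero unless $z$ lies on a fibre $f$ of some $F_i\to\ell'_i$. In that case $\pi_2^*\cO_{z^\circ}$ has cohomology sheaves $\cO_f$ in degree $0$ and $\cO_f(-1)$ in degree $-1$. So the third fibre is an extension of $\cO_f(-1)$ by $\cO_f(-1)[1]$. It lies in $\cU$, since $\cO_f(-1)$ is the cone of a morphism $A_i(-1)\to A_i$. The same computation on $X^\circ$, pulled back by $\pi_2$, shows that the second fibre is zero or an extension of $Q$ by $Q[1]$, where $Q$ is the cone of a morphism $B_j(-1)\to B_j$. Hence $I_z\in\cU$.

The triangle $\cO_X\to\cO_z\to I_z[1]$ now shows that $\cO_z\in\cU$. Also $\Hom(\cU[1],\cO_z)=0$, as $\EE$ consists of sheaves. So $\cO_z\in\cH$. For $l<r$, we have $\Hom^\bullet(\cO_X,G_l)=0$ because $E_r=\cO_X$, and $\Hom(I_z[1],G_l)=0$ because $I_z\in\cU$. Hence $\Hom(\cO_z,G_l)=0$, and every non-zero quotient of $\cO_z$ in $\cH$ has $G_r$ as a composition factor. By \eqref{eq:simples}, the multiplicity of $G_r$ in $\cO_z$ is $\chi(\cO_X,\cO_z)=1$. So $G_r$ does not occur in any proper subobject of $\cO_z$.

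Choose a point of $V(\EE,\phi,0)$ for which $G_r$ has phase $\frac34$ and all the other $G_l$ have phase $\frac14$. Then $\cO_z$ is stable for every $z$. All these objects lie in $\cH$ and have the same numerical class, so they have the same phase.
\end{proof}

\subsection{Proofs of the main results}

We keep the notation of Section~\ref{sec:threefold}.

\begin{theorem}[Theorem~\ref{intro:main}]\label{thm:main}
Let $n\ge9$ and $Y=Y(\EE)\subset\Stab(X_n)$. Then $Y$ contains geometric stability conditions, $H_*(Y,\Q)$ is infinite dimensional, and $\pi_k(Y)\otimes\Q$ is infinite dimensional for some $2\le k\le8n+8$.
\end{theorem}

\begin{proof}
The first claim is Lemma~\ref{lem:geometric}. For $n\ge9$ we have $n^2>8n+8=2r$. So the other claims follow from Lemma~\ref{lem:beta} and Proposition~\ref{prop:criterion}.
\end{proof}

\begin{corollary}[Corollary~\ref{intro:more}]\label{cor:more}
The manifold $\Stab(\cD)$ has a component that is not aspherical in the following cases:
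\begin{enumerate}
\item $\cD=\Db(X_n\times\PP^{d-3})$, where $d\ge3$ and $n^2>8(d-2)(n+1)$;
\item $\cD=\langle\cA_1,\dots,\cA_n,\cB_1,\dots,\cB_n\rangle$, where $n\ge9$.
\end{enumerate}
The category in {\rm(2)} is the bounded derived category of a finite dimensional algebra whose quiver is acyclic and has $4n$ vertices.
\end{corollary}

\begin{proof}
(1) Consider the full exceptional collection
$$(\EE\boxtimes\cO,\ \EE\boxtimes\cO(1),\ \dots,\ \EE\boxtimes\cO(d-3))$$
of length $(d-2)(4n+4)$. The Fourier--Mukai functors $R_{ij}\boxtimes\mathrm{id}$ and the objects $S_{ij}\boxtimes\cO$ form a system of rotations. Let $\PBr_{2n}$ act by $\beta$ on each of the $d-2$ copies of $\EE$. Each functor $-\boxtimes\cO(k)$ is fully faithful and intertwines $R_{ij}$ with $R_{ij}\boxtimes\mathrm{id}$. Hence (a) and (b) hold, and Proposition~\ref{prop:criterion} applies.

(2) By Lemma~\ref{lem:pants}, $\cD$ contains all $S_{ij}$, so the system of rotations restricts to $\cD$. The homomorphism $\beta$ takes values in $\Br_{4n}$, and $n^2>8n$. Thus Proposition~\ref{prop:criterion} applies again.

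Finally, by \eqref{eq:AB} the objects $A_i(k)[-1]$ and $B_j(k)$, for $k\in\{-1,0\}$, form a full strong exceptional collection in $\cD$. By \cite{Bo89}, $\cD$ is equivalent to the bounded derived category of its endomorphism algebra.
\end{proof}

\section{Connectedness versus contractibility}

On $X_n$, every rotation preserves the component $Y$. In this section, we show that the opposite behaviour occurs when two curves meet twice.

In $\PP^3$ with coordinates $(y_0:y_1:y_2:y_3)$, consider the line and the conic
$$\ell=\{y_1=y_3=0\},\qquad\ell'=\{y_3=0,\ y_0y_2=y_1^2\}.$$
Any line and smooth conic meeting in two distinct points can be brought to this form. Let $X'$ be the blow-up of $\PP^3$ along $\ell$ and then along the strict transform of $\ell'$.

\begin{theorem}[Theorem~\ref{intro:disconnected}]\label{thm:disconnected}
The manifold $\Stab(X')$ has infinitely many connected components.
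\end{theorem}

\begin{proof}
Theorem~\ref{thm:orlov} gives a full exceptional collection $\EE$ of length $8$ on $X'$, induced by line bundles on $\ell'$, $\ell$ and $\PP^3$. Put $Y=Y(\EE)$. As in Section~\ref{sec:threefold}, there are disjoint $(-1,-1)$-curves $C_1$ and $C_2$ over the two points of $\ell\cap\ell'$. They define a system of two rotations $R_1,R_2$.

The involution interchanging $y_0$ and $y_2$ preserves $\ell$ and $\ell'$, so it lifts to $X'$. Let $g$ be the induced autoequivalence. The involution interchanges $C_1$ and $C_2$, hence $gR_1\cong R_2g$. Since line bundles on $\ell'$, $\ell$ and $\PP^3$ are determined by their degrees, $g$ fixes each member of $\EE$ up to isomorphism. So $g$ acts trivially on $\Lambda$ and fixes the charts of $\EE$ pointwise. By Theorem~\ref{thm:bridgeland}, the fixed locus of an autoequivalence that acts trivially on $\Lambda$ is open and closed. Therefore $g$ fixes $Y$ pointwise.

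Suppose that $R_1^kY=Y$, and let $\sigma\in Y$. Then
$$R_1^k\sigma=gR_1^k\sigma=R_2^kg\sigma=R_2^k\sigma.$$
By Lemma~\ref{lem:key}(1), this forces $k=0$. So the components $R_1^kY$, $k\in\Z$, are pairwise distinct.
\end{proof}

In view of \eqref{eq:component}, the collections $R_1^k\EE$ lie in different braid group orbits. This is the phenomenon found for surfaces in \cite{CHS23}, see Example~\ref{ex:torus}.

Without exceptional collections we cannot tell whether the rotations preserve a component, but Lemma~\ref{lem:key} still applies to the whole stability manifold.

\begin{proposition}\label{prop:quintic}
Let $X$ be a smooth projective threefold containing more than $2\,\mathrm{rk}\,\Lambda$ pairwise disjoint $(-1,-1)$-curves. If $\Stab(X)$ is non-empty, then $H_*(\Stab(X),\Q)$ is infinite dimensional. This is the case for a general quintic threefold.
\end{proposition}

\begin{proof}
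Apply Lemma~\ref{lem:key} with $M=\Stab(X)$. A general quintic has $\mathrm{rk}\,\Lambda=4$, and its $2875$ lines are pairwise disjoint $(-1,-1)$-curves \cite{Ka86}. It admits stability conditions by \cite{Li19}.
\end{proof}

\section{Examples and remarks}

In this section, we describe the surfaces behind the construction and the limits of the method. Nothing here is used in the proofs above. As in \cite{CES25}, a boundary component with $m$ stops and winding number $\omega$ is recorded by the pair $(m,m-\omega)$.

\begin{example}\label{ex:pants}
Let $\cW=\langle\cA_i,\cB_j\rangle$. Linear forms act on the spaces \eqref{eq:AB} through their values at $x_{ij}$. Hence $\cW$ is the derived category of the gentle algebra
$$\bullet\overset{x_1}{\underset{y_1}{\rightrightarrows}}\bullet\overset{z}{\longrightarrow}\bullet\overset{x_2}{\underset{y_2}{\rightrightarrows}}\bullet,\qquad y_1z=zy_2=0.$$
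Its surface is a pair of pants with one stop on each boundary component. The pairs are $(1,1)$, $(1,1)$, $(1,3)$, so the winding numbers are $0$, $0$, $-2$. The object $S_{ij}$ is the arc along the third component, and $R_{ij}$ is the rotation of that component.

Mutating a two-term decomposition twice amounts to applying the Serre functor of $\cW$. So Lemma~\ref{lem:pants} reflects the fact that this functor is, up to a shift, the product of the three boundary rotations. By \cite[Theorem 2]{CES25}, the lower and upper Serre dimensions of $\cW$ are $1$ and $3$. Their difference is the rate at which $R_{ij}$ moves the phase of $S_{ij}$ in Lemma~\ref{lem:key}.
\end{example}

\begin{example}\label{ex:torus}
On $X'$, the two copies of $\Db(\PP^1)$ are glued at two points. They generate the derived category of the gentle algebra with quiver $\bullet\rightrightarrows\bullet\rightrightarrows\bullet\rightrightarrows\bullet$ from \cite[Example 4.6]{CES25}. Its surface is a torus with two boundary components, each with one stop and winding number $-2$. This is one of the surfaces of \cite{CHS23}, and the autoequivalence $g$ plays the role of the hyperelliptic involution.
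\end{example}

\begin{remark}
By \eqref{eq:S}, the central charge of $S_{ij}$ has the form $v_j-u_i$. The group in Lemma~\ref{lem:abelian} is the fundamental group of the complement of the hyperplanes $u_i=v_j$ in $\CC^{2n}$. Covers of such complements are familiar from stability conditions on small resolutions \cite{To08}. For $n=2$, this arrangement is the product of a line with four generic planes in $\CC^3$, and its complement has non-zero $\pi_2$ by \cite{Ha75}. This suggests that $\pi_2(Y)\ne0$ already for $n=2$, but we do not prove it. The count in Lemma~\ref{lem:key} requires no description of $Y$ outside the charts, and for the same reason it does not locate the non-trivial classes.
\end{remark}

\begin{remark}
The dimension three enters through the equality $\chi(S_{ij},S_{ij})=0$, which allows $n^2$ orthogonal spherical objects to span a lattice of rank only $2n-1$. On a smooth projective surface, a spherical object has $\chi(S,S)=2$, so pairwise orthogonal ones are linearly independent. Their twists therefore never satisfy the inequality in Lemma~\ref{lem:key}. Our method leaves open the case of surfaces, and also the contractibility of individual components for Calabi--Yau threefolds.
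\end{remark}

\end{document}
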